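\documentclass[12pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture*}{Classical Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\E}{\mathcal{E}}

\title{On the Exponent $1/3$ for Sums of Coefficients of Cusp Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sum of the first $X$ normalized Fourier coefficients of a cusp form is an analogue of
the error term in the Gauss Circle problem. In both problems the Voronoi formula gives the
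exponent $1/3$, and the truth is expected to be $1/4$. For the circle, the exponent $1/3$
was lowered a century ago. For cusp forms that are not dihedral, only a small power of
$\log X$ has been saved.

We first prove the bound $O(X^{1/3-\delta})$, with an absolute $\delta>0$, for every cusp
form of weight one, including the tetrahedral, octahedral, and icosahedral forms. More
generally, we lower Landau's exponent $(m-1)/(m+1)$ for every Artin $L$-function of degree
$m\geq 2$ that is holomorphic away from $s=1$.

We then treat holomorphic cusp forms of arbitrary integral weight. For these we obtain
cancellation in the critical range of the Voronoi sum and prove the bound
$O(X^{1/3}(\log X)^{-0.717})$. The best previous exponent of the logarithm was
$-0.151\ldots$. We do not obtain a power saving for general forms of weight at least two.
\end{abstract}

\section{Introduction}

\subsection{The Gauss Circle Problem and Cusp Forms}

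Sierpi\'nski showed in 1906 that a disk of radius $\sqrt X$ centered at the origin contains
$\pi X+O(X^{1/3})$ lattice points. The exponent $1/3$ results from applying the Voronoi
formula and estimating the dual sum term by term. In 1923, van der Corput found cancellation
in the dual sum and went below $1/3$. The conjectured exponent is $1/4+\epsilon$.

Now let $f(z)=\sum_{n\geq1}a(n)e(nz)$ be a holomorphic cusp form of integral weight $k$ on
a congruence subgroup, and write
\[
  S_f(X):=\sum_{n\leq X}a(n).
\]
These partial sums are a central subject of Lowry-Duda's thesis~\cite{LD}, where the
analogue of the circle conjecture has the following name.

\begin{conjecture*}
  For every $\epsilon>0$, we have $S_f(X)\ll X^{\frac{k-1}{2}+\frac14+\epsilon}$.
\end{conjecture*}

Chandrasekharan and Narasimhan~\cite{CN64} proved this in mean square. For individual $X$,
the Voronoi formula and Deligne's bound give the exponent $\frac{k-1}{2}+\frac13+\epsilon$,
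and Hafner and Ivi\'c~\cite{HI} removed the $\epsilon$. The thesis~\cite{LD} develops new
Dirichlet series for studying $S_f$, and its conclusion singles out the individual bound as
a result that these series do not improve.

Rankin~\cite{Rankin} and Wu~\cite{Wu} saved powers of $\log X$ by using the fact that
$|a(n)|n^{-(k-1)/2}$ is small on average. With the Sato--Tate conjecture, now a
theorem~\cite{BLGHT}, this approach gives
\begin{equation}\label{eq:rankin}
  S_f(X)\ll X^{\frac{k-1}{2}+\frac13}(\log X)^{-(1-\frac{8}{3\pi})},
  \qquad 1-\frac{8}{3\pi}=0.1511\ldots.
\end{equation}
This is recorded as the best known bound in the recent paper~\cite{XZ}. None of these
arguments uses cancellation in the critical part of the dual sum. To our knowledge, power
savings over $1/3$ have been available only for dihedral forms, where $S_f(X)$ is a
weighted count of lattice points in the plane.

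The same question arises in every degree. For an $L$-function of degree $m$ with
coefficients of size $O(n^\epsilon)$, the method of Landau and of Chandrasekharan and
Narasimhan~\cite{CN62} evaluates the partial sums with an error
$O(X^{\frac{m-1}{m+1}+\epsilon})$. Smaller exponents are known for special $L$-functions.
Examples are Dedekind zeta functions~\cite{Muller,Nowak}, products of three Dirichlet
$L$-functions~\cite{FI}, and, under the Ramanujan conjecture, convolutions on
$\GL(3)\times\GL(2)$~\cite{LS}.

\subsection{Outline and Statements of Main Results}

Our first result passes the exponent $1/3$ for all cusp forms of weight one.

\begin{theorem}\label{thm:weightone}
  There is an absolute constant $\delta>0$ such that every cusp form $f$ of weight one on
  a congruence subgroup satisfies
  \[
    S_f(X)\ll_f X^{\frac13-\delta}.
  \]
\end{theorem}

The proof works with the Galois representation attached to $f$, and it extends to every
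degree.

\begin{theorem}\label{thm:artin}
  For each $m\geq2$ there is a constant $\delta_m>0$ with the following property. Let
  $\rho:\Gal(\overline{\mathbb Q}/\mathbb Q)\to\GL(m,\mathbb C)$ be an Artin representation
  whose $L$-function $L(s,\rho)=\sum\lambda_\rho(n)n^{-s}$ is holomorphic away from $s=1$.
  Then
  \[
    \sum_{n\leq X}\lambda_\rho(n)=\Res_{s=1}\frac{L(s,\rho)X^s}{s}
    +O_\rho\big(X^{\frac{m-1}{m+1}-\delta_m}\big).
  \]
\end{theorem}

The constants $\delta$ and $\delta_m$ are effective, though very small, and we do not try
to optimize them.

\begin{remark}
  For $m=2$ and $m=3$ the exponent in Theorem~\ref{thm:artin} is below $1/2$, which is all
  that the Riemann Hypothesis for $L(s,\rho)$ is known to give (see~\cite{FI}). For large
  $m$, the recently announced zero-free half-planes for Hecke $L$-functions~\cite{Liu}
  would give stronger bounds. We use no information about zeros.
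\end{remark}

In general weight we improve~\eqref{eq:rankin}.

\begin{theorem}\label{thm:log}
  Let $f$ be a holomorphic cusp form of integral weight $k\geq1$ on a congruence subgroup.
  For every $\epsilon>0$ and $X\geq2$,
  \[
    S_f(X)\ll_{f,\epsilon}X^{\frac{k-1}{2}+\frac13}(\log X)^{-(1-\frac{8}{9\pi})+\epsilon},
    \qquad 1-\frac{8}{9\pi}=0.71705\ldots.
  \]
  In particular, Ramanujan's function satisfies
  $\sum_{n\leq X}\tau(n)\ll X^{35/6}(\log X)^{-0.717}$.
\end{theorem}

Theorem~\ref{thm:log} saves only a power of the logarithm. For forms of weight at least two
without complex multiplication, a power saving remains open.

Section~\ref{sec:background} collects standard facts. Sections~\ref{sec:bilinear}
and~\ref{sec:artin} contain the exponential sum estimates, and the three theorems are
deduced in Section~\ref{sec:main}. Section~\ref{sec:conclusion} describes what stands in the
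way of a power saving in higher weight.

\subsection*{Overview of Methodology}

Let $\lambda(n)$ denote the normalized coefficients of a newform. To go below $X^{1/3}$ we
need cancellation in
\begin{equation}\label{eq:critical}
  \sum_{N<n\leq2N}\lambda(n)e(t\sqrt n),\qquad |t|\asymp\sqrt X,\quad N\approx X^{1/3}.
\end{equation}
The phase has size $N^2$. Jutila's transformation method~\cite{Jutila} requires a phase of
size less than $N^{3/2}$, and a second application of the Voronoi formula only returns the
original sum. We therefore use the Euler product in~\eqref{eq:critical}, and make no
further use of modularity. The point is that $e(t\sqrt n)$ is very far from being
multiplicative, so every bilinear sum with two long variables has a power saving.

For a general newform we insert a factor $\log n$ and open it as a convolution. This saves
almost a whole logarithm in~\eqref{eq:critical}. The device is due to Montgomery and
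Vaughan~\cite{MV}, and it has been applied to automorphic coefficients with linear and
nilsequence twists in~\cite{JLW,HW}.

In weight one, Brauer's theorem writes $L(s,f)$ as a quotient of Hecke $L$-functions. We
remove the denominator with Heath-Brown's identity~\cite{HB}. Each resulting term is either
bilinear or contains a long sum over the ideals of a number field. The latter is a sum over
a lattice, where van der Corput's method applies however large the phase is. Sums over
ideals were treated by this method in~\cite{Muller,Nowak}, and sieve identities in number
fields were used by Akbal and G\"ulo\u{g}lu~\cite{AG} for monomial phases over Chebotarev
primes. These tools are classical. What appears to be new is their use in the dual sum of a
cusp form.

\section{Background}\label{sec:background}

\subsection{Notation Reference}

We write $e(x)=e^{2\pi ix}$, and $\|\alpha\|$ for the $\ell^2$ norm of a sequence. Fix
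$0<\theta<1$ and $A\geq2$. For a sequence $c$, define
\begin{equation}\label{eq:E}
  \E_c(N)=\E_c(N;\theta,A):=\sup_{I,\,t}\Big|\sum_{n\in I}c(n)e(tn^\theta)\Big|,
\end{equation}
where $I$ ranges over the subintervals of $(N,2N]$ and $t$ ranges over the real numbers with
\[
  N^{1/A}\leq|t|N^\theta\leq N^A.
\]
Both signs of $t$ are allowed, so $\E_{\bar c}=\E_c$. Implied constants may depend on
$\theta$, $A$, $\epsilon$, and the fixed form, representation, or character. They never
depend on $I$ or $t$.

\subsection{Coefficients of Newforms}\label{ssec:newforms}

After rescaling $z$, a cusp form on a congruence subgroup is a cusp form on some
$\Gamma_1(q)$. It is then a linear combination of forms $g(dz)$ with $g$ a normalized
newform. So in Theorems~\ref{thm:weightone} and~\ref{thm:log} we may assume that $f$ is a
normalized newform, of weight $k$, level $q$, and arbitrary nebentypus. Write
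$a(n)=\lambda(n)n^{(k-1)/2}$. By partial summation, it is enough to estimate
$\sum_{n\leq X}\lambda(n)$.

Define $\Lambda_f$ by $-L'(s,f)/L(s,f)=\sum\Lambda_f(n)n^{-s}$, where
$L(s,f)=\sum\lambda(n)n^{-s}$. The theorems of Deligne~\cite{Deligne} and Deligne and
Serre~\cite{DS}, and the Rankin--Selberg estimate, give
\begin{equation}\label{eq:deligne}
  |\lambda(n)|\leq d(n),\qquad |\Lambda_f(n)|\leq2\Lambda(n),\qquad
  \sum_{n\leq x}|\lambda(n)|^2\ll x.
\end{equation}
If $k=1$, then $L(s,f)=L(s,\rho)$ for a two-dimensional Artin representation
$\rho$~\cite{DS}.

Suppose that $k\geq2$, and put $\mu=8/(3\pi)$. Then
\begin{equation}\label{eq:ST}
  \sum_{p\leq x}\frac{|\lambda(p)|}{p}\leq(\mu+o(1))\log\log x.
\end{equation}
If $f$ does not have complex multiplication, this follows from the Sato--Tate
law~\cite[Theorem~B]{BLGHT}, since
$\frac2\pi\int_0^\pi|2\cos\phi|\sin^2\phi\,d\phi=\mu$. If $f$ has complex multiplication,
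then $\lambda(p)$ vanishes on a set of primes of density $1/2$, while $|\lambda(p)|^2$ has
logarithmic mean $1$ by Rankin--Selberg theory. Cauchy's inequality then
gives~\eqref{eq:ST} with the smaller constant $1/\sqrt2$.

Shiu's theorem~\cite{Shiu}, applied to the multiplicative function $|\lambda|\leq d$, shows
for $x^{1/4}\leq H\leq x/2$ that
\begin{equation}\label{eq:shiu}
  \sum_{|n-x|\leq H}|\lambda(n)|\ll\frac{H}{\log x}
  \exp\Big(\sum_{p\leq 2x}\frac{|\lambda(p)|}{p}\Big)\ll H(\log x)^{\mu-1+\epsilon}.
\end{equation}

\subsection{Van der Corput's Estimate}

The derivative tests of van der Corput~\cite[Theorems~5.9, 5.11, and~5.13]{Titchmarsh} state
the following. Let $j\geq2$ and $\kappa=2^{j-1}$. If a real function $F\in C^j$ satisfies
$0<\xi\leq|F^{(j)}|\leq h\xi$ on an interval $I$ of length $|I|\geq1$, then
\begin{equation}\label{eq:vdc}
  \sum_{n\in I}e(F(n))\ll_j h^{2/\kappa}|I|\,\xi^{1/(2\kappa-2)}
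  +|I|^{1-2/\kappa}\xi^{-1/(2\kappa-2)}.
\end{equation}
We need only the following crude consequence.

\begin{lemma}\label{lem:vdc}
  Let $B\geq2$, $C\geq1$, $R\geq2$, and $0<\Delta\leq1$. Let $T=R^\tau$ with
  $1/B\leq\tau\leq B$, and set
  \[
    j=\max\big(2,\lceil\tau+\tfrac12\rceil\big),\qquad \sigma=\sigma(B)=2^{-B-3}.
  \]
  If $F\in C^j$ is real and $\Delta TR^{-j}\leq|F^{(j)}|\leq CTR^{-j}$ on an interval $I$ of
  length at most $CR$, then
  \[
    \sum_{n\in I}e(F(n))\ll_{B,C}\Delta^{-1}R^{1-\sigma}.
  \]
\end{lemma}

\begin{proof}
  We may assume that $|I|\geq1$. Apply~\eqref{eq:vdc} with $\xi=\Delta R^{\tau-j}$ and
  $h=C/\Delta$. We have $j-\tau\geq\frac12$ and $\kappa\leq2^{B+1/2}$, so the first term is
  $O(\Delta^{-1}R^{1-1/(4\kappa)})$. If $j=2$, the second term is
  $O(\Delta^{-1}R^{1-\tau/2})$. If $j\geq3$, then $j-\tau<\frac32$ and
  $2\kappa-2\geq\frac32\kappa$, so the second term is $O(\Delta^{-1}R^{1-1/\kappa})$. Each
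  of these exponents is at most $1-\sigma$.
\end{proof}

\section{On Bilinear Sums and Hecke Eigenvalues}\label{sec:bilinear}

We begin with the bilinear estimate that underlies all three theorems. It is important that
no logarithm or factor $(UV)^\epsilon$ is lost.

\begin{lemma}\label{lem:bilinear}
  There is $\sigma_1>0$, depending only on $A$, for which the following holds. Let $\alpha$
  and $\beta$ be sequences supported on $(U,2U]$ and $(V,2V]$, where $U,V\geq\frac12$. Let
  $I$ be an interval, and suppose that $T:=|t|(UV)^\theta$ satisfies
  $(UV)^{1/A}\leq T\leq(UV)^A$. Then
  \[
    \sum_{uv\in I}\alpha(u)\beta(v)e\big(t(uv)^\theta\big)
    \ll\|\alpha\|\,\|\beta\|\,(UV)^{1/2}\min(U,V)^{-\sigma_1}.
  \]
\end{lemma}

\begin{proof}
  By symmetry assume that $U\leq V$. We may also assume that $U$ is large, since otherwise
  the bound is trivial. By Cauchy's inequality, the square of the sum is at most
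  \[
    \|\beta\|^2\sum_{u,u'}|\alpha(u)\alpha(u')|\,|W(u,u')|,\qquad
    W(u,u')=\sum_v e\big(t(u^\theta-u'^\theta)v^\theta\big).
  \]
  Here $v$ runs over the subinterval of $(V,2V]$ on which both $uv$ and $u'v$ lie in $I$.

  Put $B=2A+1$ and $\sigma=\sigma(B)$. The phase in $W(u,u')$ has size
  \[
    T':=|t|\,|u^\theta-u'^\theta|\,V^\theta\asymp T\,\frac{|u-u'|}{U},
  \]
  and $T'\leq V^B$ because $T\leq V^{2A}$. For each fixed $j$, the $j$th derivative of the
  phase is $\asymp T'V^{-j}$ in absolute value. So if $T'\geq V^{1/B}$, then
  Lemma~\ref{lem:vdc} gives $W(u,u')\ll V^{1-\sigma}$.

  For the remaining pairs we use $W(u,u')\ll V$. As $T\geq V^{1/A}\geq V^{2/B}$, each $u$
  occurs in $O(1+UV^{1/B}/T)=O(1+UV^{-1/B})$ such pairs. Using
  $2|\alpha(u)\alpha(u')|\leq|\alpha(u)|^2+|\alpha(u')|^2$, we find that the square of the
  sum is
  \[
    \ll\|\alpha\|^2\|\beta\|^2\big(V+UV^{1-1/B}+UV^{1-\sigma}\big)
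    \ll\|\alpha\|^2\|\beta\|^2\,UV\cdot U^{-\sigma}.
  \]
  The lemma follows with $\sigma_1=\sigma/2$.
\end{proof}

\begin{proposition}\label{prop:log}
  Let $\lambda(n)$ be the normalized coefficients of a newform. For any fixed $0<\theta<1$
  and $A\geq2$, and all $N\geq16$,
  \[
    \E_\lambda(N;\theta,A)\ll\frac{N\log\log N}{\log N}.
  \]
\end{proposition}

\begin{proof}
  We may assume that $N$ is large. Let $I$ and $t$ be as in~\eqref{eq:E}. Since
  $\lambda(n)\log n=\sum_{uv=n}\Lambda_f(u)\lambda(v)$, we have
  \begin{equation}\label{eq:openlog}
    \sum_{n\in I}\lambda(n)(\log n)e(tn^\theta)=\sum_{U,V}\Sigma(U,V),\qquad
    \Sigma(U,V)=\sum_{\substack{U<u\leq2U,\ V<v\leq2V\\ uv\in I}}
    \Lambda_f(u)\lambda(v)e\big(t(uv)^\theta\big).
  \end{equation}
  Here $U$ and $V$ run over $\frac12,1,2,4,\ldots$ subject to $N/4<UV<2N$. Each value of
  $\min(U,V)$ occurs $O(1)$ times.

  We bound $\Sigma(U,V)$ in two ways. By~\eqref{eq:deligne} and Chebyshev's bound,
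  $\sum_{u\leq2U}|\Lambda_f(u)|\ll U$ and $\sum_{v\leq2V}|\lambda(v)|\ll V$. Hence
  $\Sigma(U,V)\ll N$. We also have $\sum_{u\leq2U}|\Lambda_f(u)|^2\ll U\log N$ and
  $\sum_{v\leq2V}|\lambda(v)|^2\ll V$. Lemma~\ref{lem:bilinear}, with $2A$ in place of $A$,
  therefore gives
  \[
    \Sigma(U,V)\ll N(\log N)^{1/2}\min(U,V)^{-\sigma_1}.
  \]

  Use the first bound for the $O(\log\log N)$ pairs with
  $\min(U,V)\leq(\log N)^{1/\sigma_1}$. On the other pairs the second bound sums
  geometrically to $O(N)$. Thus~\eqref{eq:openlog} is $O(N\log\log N)$, uniformly in $I$.
  Partial summation removes the weight $\log n$ and completes the proof.
\end{proof}

\section{On Exponential Sums with Artin Coefficients}\label{sec:artin}

The goal of this section is to replace the logarithmic saving in
Proposition~\ref{prop:log} by a power, for the coefficients of an Artin $L$-function. No
holomorphy is assumed here.

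\begin{theorem}\label{thm:expsum}
  Let $\rho$ be an Artin representation of $\Gal(\overline{\mathbb Q}/\mathbb Q)$ of
  dimension $m$, and fix $0<\theta<1$ and $A\geq2$. There is $\eta>0$, depending only on
  $m$ and $A$, such that
  \[
    \E_{\lambda_\rho}(N;\theta,A)\ll N^{1-\eta}.
  \]
\end{theorem}

We first prove the corresponding bound for Hecke $L$-functions. We then decompose
$\lambda_\rho$ into pieces covered by that bound or by Lemma~\ref{lem:bilinear}.

\subsection{Sums over Ideals}

\begin{proposition}\label{prop:ideals}
  Let $\psi$ be a ray class character of a number field $K$ of degree $d$, and let
  $b(n)=\sum_{\Nm\mathfrak a=n}\psi(\mathfrak a)$. There is $\sigma_2>0$, depending only on
  $d$ and $A$, such that
  \[
    \E_b(M;\theta,A)\ll M^{1-\sigma_2}.
  \]
\end{proposition}

\begin{proof}
  We may assume that $M$ is large. Let $I\subset(M,2M]$ and $t$ be as in~\eqref{eq:E}, and
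  put $T=tM^\theta$. For some integral ideal $\mathfrak f$, the character $\psi$ is
  supported on ideals prime to $\mathfrak f$ and is constant on the narrow ray classes
  modulo $\mathfrak f$. It therefore suffices to bound
  \[
    \Sigma=\sum_{\substack{\mathfrak a\in\mathcal C\\ \Nm\mathfrak a\in I}}
    e\big(T(\Nm\mathfrak a/M)^\theta\big),
  \]
  where $\mathfrak a$ runs over the integral ideals in one such class $\mathcal C$.

  \medskip\noindent\emph{Passing to a lattice.}
  Fix an integral ideal $\mathfrak b\in\mathcal C^{-1}$. Let $K^+$ be the identity component
  of $(K\otimes\mathbb R)^\times$, and let $\mathcal U$ be the group of totally positive
  units congruent to $1$ modulo $\mathfrak f$. The relation $\mathfrak a\mathfrak b=(x)$
  identifies the integral ideals in $\mathcal C$ with the $\mathcal U$-orbits of elements
  \[
    x\in K^+\cap\{x\in\mathfrak b:x\equiv1\bmod\mathfrak f\}.
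  \]
  The set in braces is a coset of the lattice $\mathfrak b\mathfrak f$. Choose a
  $\mathbb Z$-basis $e_1,\ldots,e_d$ of this lattice. This identifies $K\otimes\mathbb R$
  with $\mathbb R^d$, the coset with some $x_0+\mathbb Z^d$, and the norm with the form
  \[
    P(x)=\prod_{\iota:K\to\mathbb C}\big(\iota(e_1)x_1+\cdots+\iota(e_d)x_d\big).
  \]
  The factors of $P$ are pairwise non-proportional, and each involves $x_1$.

  By Dirichlet's unit theorem, $\mathcal U$ is discrete and cocompact in the norm one
  subgroup of $K^+$. So there is a nonnegative $\omega_0\in C_c^\infty(K^+)$ for which
  $\omega_1(x)=\sum_{\varepsilon\in\mathcal U}\omega_0(\varepsilon x)$ is positive whenever
  $x\in K^+$ and $\frac12\leq P(x)\leq3$. Take a smooth $\chi$ supported in $(\frac12,3)$
  and equal to $1$ on $[1,2]$, and put $\omega=\chi(P)\omega_0/\omega_1$, extended by zero
  to $\mathbb R^d$. Then $\omega$ is smooth and supported in a fixed cube
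  $\mathcal Q$. Moreover $\sum_\varepsilon\omega(\varepsilon x)=1$ for $x\in K^+$ with
  $1\leq P(x)\leq2$. With $R=(M\Nm\mathfrak b)^{1/d}$ and $I'=I/M\subset(1,2]$, we obtain
  \begin{equation}\label{eq:lattice}
    \Sigma=\sum_{\substack{x\in x_0+\mathbb Z^d\\ P(x/R)\in I'}}
    \omega(x/R)\,e\big(TP(x/R)^\theta\big).
  \end{equation}
  For large $M$ we have $R^{1/B}\leq|T|\leq R^B$ with $B=2Ad$. Let $j\leq B+2$ and $\sigma$
  be the quantities attached to $|T|$, $R$, and $B$ in Lemma~\ref{lem:vdc}.

  \medskip\noindent\emph{The derivatives of the phase.}
  Write $\partial=\partial/\partial x_1$. Where $P>0$ we have
  $\partial^jP^\theta=P^{\theta-j}Q_j$, with
  \[
    Q_0=1,\qquad Q_{i+1}=(\theta-i)Q_i\,\partial P+P\,\partial Q_i.
  \]
  Thus $Q_j$ is a real form of degree $D=j(d-1)$. At a complex zero of $P$, the recursion
  gives
  \[
    Q_j=\theta(\theta-1)\cdots(\theta-j+1)(\partial P)^j.
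  \]
  This is nonzero at a point where exactly one factor of $P$ vanishes. Hence $Q_j$ is not
  identically zero.

  Put $\Delta=R^{-\sigma/2}$, and call a point $x\in(x_0+\mathbb Z^d)\cap R\mathcal Q$
  \emph{bad} if $|Q_j(x/R)|<\Delta$. If $d=1$, then $Q_j$ is a nonzero constant and there
  are no bad points. If $d\geq2$, fix $v\in\mathbb Z^d$ with $Q_j(v)\neq0$. The points in
  question lie on $O(R^{d-1})$ progressions $x+\mathbb Zv$. On each one,
  \[
    Q_j(x+\ell v)=Q_j(v)\prod_{i=1}^D(\ell-\zeta_i)
  \]
  for some $\zeta_i\in\mathbb C$. A bad point has $|Q_j(x+\ell v)|<\Delta R^D$, and so
  $|\ell-\zeta_i|\ll\Delta^{1/D}R$ for some $i$. The number of bad points is therefore
  \begin{equation}\label{eq:bad}
    \ll R^{d-1}\big(1+\Delta^{1/D}R\big)\ll R^{d-\sigma/(2D)}.
  \end{equation}

  \medskip\noindent\emph{Summing along lines.}
  Fix $x_2,\ldots,x_d$, which can be done in $O(R^{d-1})$ ways. The conditions
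  \[
    x/R\in\mathcal Q,\qquad P(x/R)\in I',\qquad |Q_j(x/R)|\geq\Delta
  \]
  are polynomial inequalities of bounded degree. They restrict $x_1$ to a union of $O(1)$
  intervals of length $O(R)$. On each interval, $F(x_1)=TP(x/R)^\theta$ satisfies
  \[
    2^{-j}\Delta|T|R^{-j}\leq|F^{(j)}(x_1)|\ll|T|R^{-j},
  \]
  and the weight $\omega(x/R)$ is bounded and has bounded variation. By
  Lemma~\ref{lem:vdc} and partial summation, each line contributes
  $O(\Delta^{-1}R^{1-\sigma})=O(R^{1-\sigma/2})$ to~\eqref{eq:lattice}.

  We combine this with~\eqref{eq:bad}, noting that $D\leq(B+2)d$ and $R^d\asymp M$. This
  proves the proposition with $\sigma_2=\sigma/\big(2(B+2)d^2\big)$.
\end{proof}

\subsection{Decomposing $L(s,\rho)$}

The saving in Proposition~\ref{prop:ideals} depends on the degree of the field. To get an
exponent depending only on $m$, we use Brauer's theorem in the following form.

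\begin{lemma}\label{lem:brauer}
  For each $m$ there is a number $J(m)$ such that every Artin $L$-function of degree $m$
  over $\mathbb Q$ can be written as
  \[
    L(s,\rho)=\prod_{i=1}^rL(s,\psi_i)^{\pm1},
  \]
  where each $\psi_i$ is a primitive ray class character of a number field of degree at
  most $J(m)$.
\end{lemma}

\begin{proof}
  Let $G\subset\GL(m,\mathbb C)$ be the image of $\rho$. By Jordan's theorem, $G$ has an
  abelian normal subgroup $G_0$ of index at most some $J(m)$. Brauer's theorem for $G/G_0$
  writes the trivial character as $\sum_in_i\Ind_{H_i}^G\chi_i$, where $n_i\in\mathbb Z$,
  each $H_i$ contains $G_0$, each $H_i/G_0$ is nilpotent, and each $\chi_i$ is linear.
  (See~\cite{Isaacs} for both theorems.) Multiplying by $\tr\rho$ gives
  \[
    \tr\rho=\sum_in_i\Ind_{H_i}^G\big(\chi_i\cdot\tr\rho|_{H_i}\big).
  \]

  We use the following standard fact. If $H_0$ is an abelian normal subgroup of a finite
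  group $H$ and $H/H_0$ is nilpotent, then every irreducible representation $\pi$ of $H$ is
  induced from a linear character of a subgroup containing $H_0$.

  To see this, induct on $|H|$. We may assume that $\pi$ is faithful and that $H$ is not
  abelian. Then $H$ has a non-central abelian normal subgroup $H'\supseteq H_0$. Indeed, if
  $H_0$ is not central, take $H'=H_0$. Otherwise $H$ is nilpotent, and we take the group
  generated by the center and a non-central element of the second center. As $\pi$ is
  faithful, $H'$ does not act by scalars. By Clifford's theorem, $\pi$ is induced from an
  irreducible representation of a proper subgroup containing $H'$, and the induction
  hypothesis applies.

  It follows that $\tr\rho$ is an integral combination of characters induced from linear
  characters of subgroups containing $G_0$. These subgroups have index at most $J(m)$. The
  lemma now follows from the invariance of Artin $L$-functions under induction, and from
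  Artin reciprocity.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:expsum}}

Let $N$ be large, let $I$ and $t$ be as in~\eqref{eq:E}, and put $z=(2N)^{1/2}$. Consider a
factor $L=L(s,\psi_i)$ that has exponent $-1$ in Lemma~\ref{lem:brauer}. Let $L^\flat$ be
the Dirichlet series of $1/L$, truncated to the terms $n\leq z$. The coefficients of
$1-LL^\flat$ vanish for $n\leq z$, so those of
\[
  \frac{(1-LL^\flat)^2}{L}=\frac1L-2L^\flat+L(L^\flat)^2
\]
vanish for $n\leq2N$. We may therefore replace $1/L$ by $2L^\flat-L(L^\flat)^2$ without
changing $\lambda_\rho(n)$ for $n\leq2N$.

After doing this for each such factor, $\lambda_\rho$ agrees on $[1,2N]$ with a bounded
linear combination of $O(1)$ Dirichlet convolutions $c_1*\cdots*c_\ell$, with $\ell\leq3r$.
Each $c_j$ satisfies $c_j(n)\ll n^\epsilon$. Moreover, each $c_j$ either is supported on
$n\leq z$ or is the full sequence of coefficients of some $L(s,\psi_i)$.

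Splitting the variables dyadically leaves $O((\log N)^{3r})$ sums of the form
\[
  \Sigma=\sum_{\substack{N_j<n_j\leq2N_j\\ n_1\cdots n_\ell\in I}}
  c_1(n_1)\cdots c_\ell(n_\ell)\,e\big(t(n_1\cdots n_\ell)^\theta\big),
  \qquad N_1\cdots N_\ell\asymp N.
\]

\medskip\noindent\emph{Case 1: some product of the $N_j$ lies in $[N^{1/3},N^{2/3}]$.}
Combine the corresponding variables into $u$, and the others into $v$. This gives $O(1)$
bilinear sums with $UV\asymp N$, with $\min(U,V)\gg N^{1/3}$, and with coefficients
$O(N^\epsilon)$. Lemma~\ref{lem:bilinear}, with $2A$ in place of $A$, gives
\[
  \Sigma\ll N^{1-\sigma_1/3+\epsilon}.
\]

\medskip\noindent\emph{Case 2: no product of the $N_j$ lies in $[N^{1/3},N^{2/3}]$.}
If every $N_j$ were less than $N^{1/3}$, then the first partial product $N_1\cdots N_i$ to
reach $N^{1/3}$ would be less than $N^{2/3}$, which is impossible. So some $N_j$ exceeds
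$N^{2/3}$. Since $N^{2/3}>z$, either $\Sigma=0$ or $c_j$ is the sequence $b$ of coefficients
of a Hecke $L$-function.

Fix the product $u$ of the other variables. The sum over $n_j$ is empty unless
$N/2<uN_j<2N$. In that case it is a sum of $b(n_j)e(tu^\theta n_j^\theta)$ over a
subinterval of $(N_j,2N_j]$, and
\[
  N_j^{1/(2A)}\leq|t|u^\theta N_j^\theta\leq N_j^{2A}.
\]
Proposition~\ref{prop:ideals}, with $2A$ in place of $A$, gives
\[
  \Sigma\ll N^\epsilon\,\frac{N}{N_j}\,N_j^{1-\sigma_2}\ll N^{1-2\sigma_2/3+\epsilon}.
\]

\medskip
All of the fields have degree at most $J(m)$, so we may take $\sigma_2$ to depend only on
$m$ and $A$. The number $r$ affects only the implied constant. The theorem follows with
$\eta=\frac14\min(\sigma_1,\sigma_2)$. \qed

\section{Proof of Main Theorems}\label{sec:main}

\subsection{Passing to the Dual Sum}

The next proposition reduces the partial sums of a newform to the quantities
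$\E_\lambda(N)$, without losing any logarithms.

\begin{proposition}\label{prop:voronoi}
  Let $f$ be a normalized newform of weight $k\geq1$. If $X$ is large and
  $X^{13/40}\leq H\leq X^{1/3}$, then
  \[
    \sum_{X<n\leq2X}\lambda(n)\ll
    \sum_{x\in\{X,2X\}}\ \sum_{|n-x|\leq H}|\lambda(n)|
    +\Big(\frac XH\Big)^{1/2}\sup_{X^{1/4}\leq N\leq X^{1/2}}
    \frac{\E_\lambda(N;\frac12,3)}{N}+X^{5/16}.
  \]
\end{proposition}

\begin{proof}
  Choose a smooth function $0\leq g\leq1$ that equals $1$ on $[X,2X]$, is supported in
  $[X-H,2X+H]$, and satisfies $g^{(j)}\ll_jH^{-j}$. Replacing the sharp sum by
  $\sum\lambda(n)g(n)$ costs at most the first term in the proposition.

  The Voronoi formula for a newform of level $q$~\cite[Theorem~A.4]{KMV} states that
  \[
    \sum_{n\geq1}\lambda(n)g(n)=\frac{2\pi w_f}{\sqrt q}\sum_{n\geq1}\overline{\lambda(n)}
    \int_0^\infty g(x)J_{k-1}\big(c\sqrt{nx}\big)\,dx,\qquad c=\frac{4\pi}{\sqrt q},
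  \]
  for a constant $w_f$ of absolute value $1$. For $z\geq1$ we may write
  \[
    J_{k-1}(z)=z^{-1/2}\sum_\pm e^{\pm iz}w_\pm(z),\qquad z^jw_\pm^{(j)}(z)\ll_{j}1.
  \]
  Substitute $x=y^2$ and integrate by parts $j\geq1$ times. The integral becomes a linear
  combination, with constant coefficients, of
  \[
    n^{-\frac14-\frac j2}\int\partial_y^jG_\pm(y,n)\,e^{\pm icy\sqrt n}\,dy,\qquad
    G_\pm(y,n)=y^{1/2}g(y^2)\,w_\pm(cy\sqrt n).
  \]

  Put $h=HX^{-1/2}$. The integrand is supported on $y\asymp X^{1/2}$. For $i\geq1$, the
  $i$th derivative of $g(y^2)$ is $O(h^{-i})$ and is supported on a set $Y$ of measure
  $O(h)$. Each $y$-derivative falling on another factor costs $O(X^{-1/2})$. Hence
  \[
    \big|\partial_y^jG_\pm\big|+n\big|\partial_n\partial_y^jG_\pm\big|
    \ll X^{1/4}\big(h^{-j}\mathbf 1_Y(y)+X^{-j/2}\big),
  \]
  and the integral of the right side over $y\asymp X^{1/2}$ is $O(X^{1/4}h^{1-j})$.

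  Let $\E^*(N)$ be the supremum of $|\sum_{n\in I}\lambda(n)e(t\sqrt n)|$ over intervals
  $I\subset(N,2N]$ and over the values $t=\pm cy/(2\pi)$ that occur. These satisfy
  $|t|\asymp X^{1/2}$. For each $y$, apply partial summation to the block $N<n\leq2N$. The
  block contributes
  \[
    \ll X^{1/4}N^{-3/4}(Nh^2)^{(1-j)/2}\E^*(N).
  \]
  Taking $j=1$ and $j=3$, and writing $N_0=h^{-2}=X/H^2\leq X^{7/20}$, we bound the block by
  \begin{equation}\label{eq:block}
    X^{1/4}N^{1/4}\min\Big(1,\frac{N_0}{N}\Big)\frac{\E^*(N)}{N}.
  \end{equation}

  It remains to sum~\eqref{eq:block} over dyadic $N$. By~\eqref{eq:deligne} we always have
  $\E^*(N)\ll N$. So the blocks with $N<X^{1/4}$ contribute $O(X^{5/16})$, and those with
  $N>X^{1/2}$ contribute $O(X^{1/4}N_0X^{-3/8})=O(X^{9/40})$. In the remaining blocks,
  $N^{3/2}\ll|t|\sqrt N\ll N^{5/2}$, and so $\E^*(N)\leq\E_\lambda(N;\frac12,3)$. Finally,
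  the dyadic sum of $X^{1/4}N^{1/4}\min(1,N_0/N)$ is
  $O\big((XN_0)^{1/4}\big)=O\big((X/H)^{1/2}\big)$.
\end{proof}

\subsection{Main Theorem in Weight One}

Let $f$ be a newform of weight one. Then $\lambda=\lambda_\rho$ for a two-dimensional Artin
representation $\rho$. By Theorem~\ref{thm:expsum}, we have
$\E_\lambda(N;\frac12,3)\ll N^{1-\eta}$ with an absolute $\eta>0$. Set
\[
  \gamma=\min\Big(\frac\eta6,\frac1{120}\Big),\qquad H=X^{\frac13-\gamma},
\]
so that $H\geq X^{13/40}$. Proposition~\ref{prop:voronoi} and the bound
$|\lambda(n)|\leq d(n)$ give
\[
  \sum_{X<n\leq2X}\lambda(n)\ll X^{\frac13-\gamma+\epsilon}
  +X^{\frac13+\frac\gamma2-\frac\eta4}+X^{\frac5{16}}\ll X^{\frac13-\gamma+\epsilon}.
\]
Summing over $X/2,X/4,\ldots$ and using the reduction in \S\ref{ssec:newforms} proves
Theorem~\ref{thm:weightone}, with $\delta=\gamma/2$. \qed

\subsection{Main Theorem in Arbitrary Weight}

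By Theorem~\ref{thm:weightone} and \S\ref{ssec:newforms}, we may assume that $f$ is a newform
of weight $k\geq2$. Insert~\eqref{eq:shiu} and Proposition~\ref{prop:log} into
Proposition~\ref{prop:voronoi}. This gives
\[
  \sum_{X<n\leq2X}\lambda(n)\ll H(\log X)^{\mu-1+\epsilon}
  +\Big(\frac XH\Big)^{1/2}\frac{\log\log X}{\log X}+X^{5/16}.
\]
We balance the first two terms by taking $H=X^{1/3}(\log X)^{-2\mu/3}$, and find that
\[
  \sum_{X<n\leq2X}\lambda(n)\ll X^{1/3}(\log X)^{\frac\mu3-1+\epsilon}.
\]
Since $\mu/3=8/(9\pi)$, Theorem~\ref{thm:log} follows by dyadic and partial summation. \qed

\subsection{Main Theorem for Artin $L$-functions}

Let $\rho$ be as in Theorem~\ref{thm:artin}, with conductor $q$. Its coefficients are
$O(n^\epsilon)$, and $L(s,\rho)$ satisfies Artin's functional equation, with $m$ Gamma
factors $\Gamma(\frac s2)$ or $\Gamma(\frac{s+1}2)$. By Lemma~\ref{lem:brauer} it is a
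quotient of entire functions of finite order. Since it has no pole other than at $s=1$, it
grows polynomially in vertical strips.

The truncated Voronoi formula of Friedlander and Iwaniec~\cite[Theorem~1.2]{FI} therefore
applies. (It is restated, with a corrected leading constant, in~\cite{ND}. The value of the
constant does not matter here.) For large $X$ and $1\leq N_1\leq X$, it gives
\begin{equation}\label{eq:FI}
\begin{split}
  \sum_{n\leq X}\lambda_\rho(n)-\Res_{s=1}\frac{L(s,\rho)X^s}{s}
  &=X^{\frac{m-1}{2m}}\sum_\pm c_\pm\sum_{n\leq N_1}
  \frac{\overline{\lambda_\rho(n)}}{n^{\frac{m+1}{2m}}}\,
  e\bigg(\pm m\Big(\frac{nX}{q}\Big)^{1/m}\bigg)\\
  &\qquad+O\big(X^{\frac{m-1}{m}+\epsilon}N_1^{-1/m}\big),
\end{split}
\end{equation}
with constants $c_\pm$ depending only on $\rho$.

Write $\nu=\frac{m-1}{m+1}\geq\frac13$. Let $\eta$ be the exponent in
Theorem~\ref{thm:expsum} for $\theta=1/m$ and $A=\max(m,4)$. Take
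\[
  \gamma=\min\Big(\frac\eta6,\frac1{m+1}\Big),\qquad N_1=X^{\nu+\gamma}\leq X.
\]
The error term in~\eqref{eq:FI} is then $O(X^{\nu-\gamma/m+\epsilon})$.

Split the sum in~\eqref{eq:FI} into dyadic blocks $N<n\leq2N$. The trivial bound for a
block is $(XN)^{\frac{m-1}{2m}}X^\epsilon$, and $(XN)^{\frac{m-1}{2m}}$ equals $X^\nu$ at
$N=X^\nu$. So the blocks with $N<X^{\nu/2}$ contribute $O(X^{\nu-1/24+\epsilon})$.

In the other blocks we have $N\leq X\leq N^6$. The size of the phase is then
$\asymp(NX)^{1/m}$, which lies between $N^{1/A}$ and $N^A$ for large $X$. By
Theorem~\ref{thm:expsum} and partial summation, each such block contributes
\[
  \ll(XN)^{\frac{m-1}{2m}}N^{-\eta}\ll X^{\nu+\frac\gamma2-\frac\eta6}
  \leq X^{\nu-\frac\gamma2}.
\]
There are $O(\log X)$ blocks, so Theorem~\ref{thm:artin} holds with
$\delta_m=\frac12\min(\gamma/m,\,1/24)$. \qed

\section{Conclusion and Directions for Further Investigation}\label{sec:conclusion}

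We have shown that $1/3$ is not the true exponent for any cusp form of weight one, and that
the critical dual sum~\eqref{eq:critical} has cancellation in every integral weight. The
gap between these two results comes from the primes.

Multiplicativity alone cannot save more than a logarithm in Proposition~\ref{prop:log}. A
prime $p\in(N,2N]$ divides no other integer in that interval. We may therefore change a
multiplicative function so that its values at these primes are $e(-t\sqrt p)$, or so that
they are $-e(-t\sqrt p)$. One of the two choices makes the sum~\eqref{eq:critical} at least
$\pi(2N)-\pi(N)$ in absolute value. The same obstruction for linear phases was noted by
Montgomery and Vaughan~\cite{MV}.

In weight one, Brauer's theorem rules this out, because it expresses $\lambda(p)$ in terms
of sequences that are sums over lattices. We know of no substitute for a form of higher
weight without complex multiplication. The natural next problem is to find a power saving
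in
\[
  \sum_{N<p\leq2N}\lambda(p)e(t\sqrt p),\qquad |t|\asymp N^{3/2},
\]
for example when $f$ is Ramanujan's $\Delta$.

Our arguments also say nothing about half-integral weight, where there is no Euler product.
In weight one, it would be interesting to know how close to $1/4$ the exponent can be
brought by choosing the fields in Lemma~\ref{lem:brauer} economically and using stronger
estimates than Lemma~\ref{lem:vdc}.

\end{document}
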